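\documentclass{article}
\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\Ker}{\operatorname{Ker}}

\begin{document}

\title{Irreducibility of the $n$-body problem and of its Hamilton-Jacobi equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the Lie algebra of the Galois groupoid of the $n$-body problem, in the plane and in space, for all $n\geq3$ and all positive masses. It is as large as the symplectic form, the classical integrals and the scaling symmetry allow. We deduce that the classical reduction of the problem, to order $6n-12$ in space and $4n-8$ in the plane, cannot be improved. For almost every initial condition, not even one mutual distance can be obtained by quadratures, compositions, inversions, linear differential equations of any order and nonlinear ones of lower order. More generally, the only generic solutions of the extended Hamilton-Jacobi equation that these operations produce are unions of level sets of the classical integrals. We also show that nonclassical complete solutions are not superpositions of analytic functions of few variables, and we find all the algebraic invariant differential forms of the problem.
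\end{abstract}

\section{Introduction}

The Hamilton-Jacobi method grew out of Celestial Mechanics. It replaces the search for the trajectories of a Hamiltonian $H$ by the search for a large enough family of solutions $W$ of
\begin{equation}
H\left(q,\frac{\partial W}{\partial q}\right)=\mbox{constant},\label{chje}
\end{equation}
from which the trajectories follow by quadratures and inversions.

Grillo and Padr\'on \cite{gp} extended the method to an arbitrary vector field $X$ on a manifold $M$ and an arbitrary fibration $\Pi:M\rightarrow N$. A solution of their \emph{$\Pi$-Hamilton-Jacobi equation} ($\Pi$-HJE) is a section $\sigma:N\rightarrow M$ with $X$-invariant image. A \emph{complete solution} is a local diffeomorphism $\Sigma:N\times\Lambda\rightarrow M$ made of such sections. Single trajectories, the graphs of the forms $dW$ and the level sets of first integrals are all, locally, solutions for a suitable $\Pi$. It is proved in \cite{gp} that complete solutions are locally equivalent to sets of first integrals, and that an isotropic one makes a Hamiltonian system \emph{exactly solvable}: every trajectory is obtained from known functions by linear algebra, integration and the inverse function theorem (see also \cite{g}). These are sufficient conditions. The opposite problem is to decide, for a given system, which solutions of the $\Pi$-HJE can be written down at all. In this paper we solve it for the generic solutions of the $n$-body problem.

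\bigskip

Since Lagrange and Jacobi it has been known that the classical integrals, the elimination of the nodes and the elimination of time reduce the $n$-body problem to a system of order
\begin{equation}
\rho:=6n-12\ \ \text{in space},\qquad\rho:=4n-8\ \ \text{in the plane}.\label{rho}
\end{equation}
For three bodies these orders are $6$ and $4$ (see \cite[Ch.~XIII]{whit}). The negative results concern mostly first integrals. Bruns \cite{bruns} showed that there are no new algebraic ones (see \cite{jt} for a complete proof), and Painlev\'e \cite{pain2} extended this to integrals algebraic in the velocities. Poincar\'e \cite{poin} excluded uniform integrals depending analytically on a small mass. More recently, the variational equations along homographic solutions have been used to exclude meromorphic integrability \cite{tsy,bw,com}. The strongest result of this kind known to us is that of Maciejewski, Przybylska and Combot \cite{mpc}. Using Casale's obstruction to integrability by quadratures \cite{cmr}, they prove that the planar problem is not integrable on any level of energy and angular momentum other than $(0,0)$.

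These theorems leave open whether the general trajectory can be expressed through solutions of linear equations, or of nonlinear equations of order less than $\rho$. This is the question of \emph{irreducibility}, raised for differential equations by Painlev\'e \cite{pain1} and made precise by Nishioka \cite{nish} and Umemura \cite{ume1}. Casale \cite{cirr} showed that it is governed by the \emph{Galois groupoid} of Malgrange \cite{mal} (see also \cite{ume2}). That groupoid has been computed for Painlev\'e equations \cite{cp1,cw,cd} but, as far as we know, not for the $n$-body problem.

\bigskip

Our results hold for all $n\geq3$ and all positive masses, in the plane and in space.

\begin{enumerate}
\item The Lie algebra of the Galois groupoid consists of \emph{all} the formal Hamiltonian vector fields compatible with the energy, the angular momentum and the scaling symmetry (Theorem \ref{main}).

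\item Let $\mathcal{C}_{p}$ be the class of functions built from polynomials by composition, differentiation, inversion, linear differential systems of any order and nonlinear ones of order at most $p$. A solution of the $\Pi$-HJE that belongs to $\mathcal{C}_{\rho-1}$ and meets a generic point is a union of level sets of the classical integrals (Theorem \ref{partial}).

\item Almost every trajectory belongs to $\mathcal{C}_{\rho}$, while none of its coordinates or mutual distances belongs to $\mathcal{C}_{\rho-1}$ (Theorem \ref{traj}). So the classical reduction is optimal and, in particular, the problem is not exactly solvable.

\item No complete solution other than those given by the classical integrals can be built from \emph{arbitrary} analytic functions of at most $\rho$ variables (Theorem \ref{complete}).
\end{enumerate}

We also answer, for invariant differential forms, Poincar\'e's question \cite[Vol.~III, Ch.~XXIII]{poin} of whether the problem has further algebraic integral invariants (Corollary \ref{forms}).

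The proof of the first result starts, like that of Bruns, from an expansion around the free motion and from the absence of logarithms in two successive terms. We apply this idea to differential invariants of all orders. We control the limit by Ziglin's lemma \cite{zig}, in the spirit of the specialization theorem of Casale and Davy \cite{cd}. The main step is to show that the explicit Hamiltonians obtained in this way generate, under the Poisson bracket, every admissible jet. Irreducibility then follows from a growth argument modelled on \cite{cirr}.

\bigskip

The paper is organized as follows. In Section \ref{S2} we define the classes $\mathcal{C}_{p}$ and describe them by Pfaffian systems. Section \ref{S3} contains the facts about Galois groupoids that we need. In Section \ref{S4} we compute the Galois algebra of the $n$-body problem, and in Section \ref{S5} we draw the consequences for the $\Pi$-HJE.

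\bigskip

\noindent We work over $\C$ and identify real-analytic functions with their complexifications. Varieties are irreducible, and we pass to their smooth loci without comment. A property holds at a \emph{general} (resp. \emph{very general}) point if it holds outside one (resp. countably many) proper subvarieties. Spaces of formal series carry the adic topology.

\section{Exact solvability}\label{S2}

In this section we fix what it means to write down a function, and we translate that notion into algebraic terms.

\subsection{Definition and examples}

\begin{definition}\label{class}
For $p\geq1$, let $\mathcal{C}_{p}$ be the smallest class of germs of holomorphic functions, in any number of variables $s=(s_{1},s_{2},\dots)$ and at any point, that contains the complex polynomials and is closed under the following operations.
\begin{description}
\item[O1] Composition and partial differentiation.
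\item[O2] Solving equations by the implicit function theorem.
\item[O3] Taking an invertible matrix $w(s)$, of any size, such that $\partial w/\partial s_{i}=A_{i}(s)\,w$ for all $i$, where the entries of the $A_{i}$ are in the class.
\item[O4] Taking a vector $w(s)$, with at most $p$ components, such that $\partial w/\partial s_{i}=A_{i}(s,w)$ for all $i$, where the components of the $A_{i}$ are in the class.
\end{description}
A map belongs to $\mathcal{C}_{p}$ if its components do.
\end{definition}

\begin{example}
A quadrature, that is, the passage from a closed $1$-form to a primitive, is a case of O4. Division and inversion of maps are cases of O2. Thus $\mathcal{C}_{1}$ contains, at general points, the algebraic, elementary, elliptic, abelian, hypergeometric and Mathieu functions, the modular function and the solution of Kepler's equation. The Painlev\'e transcendents belong to $\mathcal{C}_{2}$.
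\end{example}

\begin{example}
Suppose that a Hamiltonian, the symplectic form $\omega$ and an isotropic complete solution $\Sigma$ belong to $\mathcal{C}_{p}$. For fixed $\lambda\in\Lambda$, the procedure of \cite[Sec.~5.1]{gp} amounts to integrating the closed forms $i_{\partial/\partial\lambda_{j}}\Sigma^{\ast}\omega$ on $N\times\{\lambda\}$ and inverting the resulting immersion. So the trajectories belong to $\mathcal{C}_{p}$.
\end{example}

\subsection{Presentations by Pfaffian systems}

\begin{definition}
A finite list of $1$-forms, divided into consecutive blocks, is a \textbf{tower of order $p$ at a point} if each block is of one of the following two kinds.
\begin{enumerate}
\item It has at most $p$ forms, and their exterior derivatives vanish modulo the forms of this block and of the previous ones.
\item It is a square matrix $\Theta$, and $d\Theta+\Theta\wedge\Theta$ vanishes modulo the forms of the previous blocks.
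\end{enumerate}
The congruences are understood in the exterior algebra at that point. The forms need not be independent.
\end{definition}

This property is clearly preserved by pull-back.

\begin{definition}
A \textbf{presentation of order $p$} of a vector-valued holomorphic germ $u(s)$ at $s_{0}$ is a list of $1$-forms $\theta_{j}$ on the space of the variables $(s,u)$ such that:
\begin{enumerate}
\item their coefficients are rational functions over $\mathbb{Q}$, regular at $(s_{0},u(s_{0}))$;
\item together with the $ds_{i}$ they form a coframe at that point;
\item their pull-backs to the graph of $u$ vanish, and they form a tower of order $p$ at every point of that graph.
\end{enumerate}
\end{definition}

\begin{proposition}\label{pres}
Any finitely many germs of $\mathcal{C}_{p}$ at $s_{0}$ are among the components of a germ that has a presentation of order $p$.
\end{proposition}

\emph{Proof.} Presentations of $u$ and $u'$ can be concatenated to give one of $(u,u')$. A complex constant $u$ is presented by $du$. If $u$ is presented and $R(s,u)$ is a rational function over $\mathbb{Q}$, regular at the base point, we can add the component $w=R$ with the block $d(w-R)$. This gives all complex polynomials. It also gives the derivatives of $u$, because solving the equations $\theta_{j}=0$ for $du$ expresses them as such rational functions.

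For a composition $f\circ g$, let $g$ be made of components of a presented germ $u(s)$, and let $f$ be a component of a presented germ $u'(y)$. In the forms of the second presentation, replace $y$ by the corresponding coordinates of $u$. Appending these forms to the first presentation gives a presentation of $(u,u'\circ g)$.

For O2, let $f$ be made of components of a presented germ $u(s,y)$, with $f=0$ and $\partial f/\partial y$ invertible at the base point. Restrict the forms to the coordinate subspace $f=0$, and count $y$ among the dependent variables. A vector killed by the $\theta_{j}$ is tangent to the old graph. If it is also killed by $ds$ and $df$, it is zero. So the coframe condition holds. The other conditions are inherited, since the new graph lies in the old one.

For O3, present the entries of the $A_{i}$, regard them as coordinates, and put $A=\sum A_{i}\,ds_{i}$. Append the block $\Theta=w^{-1}(dw-Aw)$. Then
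\[
d\Theta+\Theta\wedge\Theta=-w^{-1}(dA-A\wedge A)\,w.
\]
On the old graph $A=dw\,w^{-1}$, so $dA-A\wedge A$ vanishes on its tangent spaces. It therefore vanishes modulo the previous forms.

For O4, present the $A_{i}$ as functions of $(s,w)$, count $w$ among the dependent variables, and append the block $dw-\sum A_{i}\,ds_{i}$. The new graph lies in the old one, so the old blocks keep their property. The derivatives of the new forms vanish on the tangent spaces of the new graph, and these spaces are the common kernel of all the forms.\ \ \ $\square$

\section{The Galois algebra of a vector field}\label{S3}

We only need the Lie algebra of the Galois groupoid at a very general point. The results of this section are due to Malgrange and Casale \cite{mal,cirr,cd}. We include short proofs of the versions that we use.

\subsection{Definition and basic properties}

Let $X$ be a rational vector field on a variety $M$. Let $R_{k}M$ be the principal bundle of \emph{frames of order $k$}, that is, of $k$-jets of local biholomorphisms $(\C^{\dim M},0)\rightarrow M$. Coordinates $x^{i}$ on $M$ induce coordinates $x_{I}^{i}$ on $R_{k}M$, indexed by the multi-indices with $|I|\leq k$. The \emph{total derivatives} are $\Delta_{a}=\sum x_{I+1_{a}}^{i}\,\partial/\partial x_{I}^{i}$. A holomorphic or formal vector field $\xi$ has the \emph{prolongation}
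\[
\hat{\xi}=\sum\Delta^{I}(\xi^{i})\,\frac{\partial}{\partial x_{I}^{i}}.
\]
Prolongation respects brackets, and $\hat{\xi}$ commutes with the $\Delta_{a}$. For a frame $\phi$ over $x$, the map $j_{x}^{k}\xi\mapsto\hat{\xi}(\phi)$ identifies $J_{x}^{k}TM$ with $T_{\phi}R_{k}M$.

\begin{definition}
The field $\mathcal{I}_{k}\subset\C(R_{k}M)$ of rational first integrals of $\hat{X}$ is the field of \textbf{differential invariants} of order $k$. The \textbf{Galois algebra} $\mathfrak{g}_{x}$ of $X$ at $x$ is the closed Lie algebra of formal vector fields at $x$ whose prolongations annihilate every $\mathcal{I}_{k}$.
\end{definition}

\begin{remark}\label{inv}
The algebra $\mathfrak{g}_{x}$ preserves every $X$-invariant rational object of the following kinds: a tensor field, a subbundle of a vector bundle associated with $R_{k}M$, and a section of such a bundle modulo an invariant subbundle. Indeed, expressing the object in a frame gives a rational map from $R_{k}M$ to a vector space, or to a Grassmannian of linear or affine subspaces. The components of this map lie in $\mathcal{I}_{k}$.
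\end{remark}

For a variety $Z$ with a given rational vector field, let $\mathcal{D}(Z)$ be the common kernel of the differentials of its rational first integrals.

\begin{lemma}\label{onto}
If a dominant map $\pi:Z'\rightarrow Z$ relates the given vector fields, then $\pi_{\ast}\mathcal{D}(Z')=\mathcal{D}(Z)$ at a general point.
\end{lemma}

\emph{Proof.} Let $K=\C(Z)$, and let $C\subset C'$ be the two fields of first integrals. Elements of $K$ that are linearly dependent over $C'$ have zero Wronskian, so they are linearly dependent over $C$. Hence $K$ and $C'$ are linearly disjoint over $C$, and
\[
\trdeg KC'=\trdeg K+\trdeg C'-\trdeg C.
\]
So the spans of $dK$ and $dC'$ meet in the span of $dC$. This is the dual form of the claim.\ \ \ $\square$

\begin{proposition}\label{jets}
For very general $x$ and every $k$, the space $j^{k}\mathfrak{g}_{x}$ is identified with $\mathcal{D}(R_{k}M)$ at the frames over $x$. In particular,
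\[
\dim j^{k}\mathfrak{g}_{x}=\trdeg\left(\C(R_{k}M)/\mathcal{I}_{k}\right).
\]
\end{proposition}

\emph{Proof.} The distribution $\mathcal{D}(R_{k}M)$ is invariant under the structure group, so it comes from a subbundle $A_{k}\subset J^{k}TM$ over a dense open set. By Lemma \ref{onto}, all the maps $A_{k+1}(x)\rightarrow A_{k}(x)$ are onto for very general $x$. So it suffices to prove that $\mathfrak{g}_{x}=\varprojlim A_{k}(x)$.

Fix a transcendence basis of each $\mathcal{I}_{k}$. For very general $x$, its elements are regular and have independent differentials at the general frames over $x$. This gives the inclusion $\subset$. Conversely, let $\xi\in\varprojlim A_{k}(x)$ and let $F$ be in one of the bases. Every $\Delta^{I}F$ is a differential invariant, so $\Delta^{I}(\hat{\xi}F)=\hat{\xi}(\Delta^{I}F)$ vanishes at the general frames over $x$. If $\hat{\xi}F$ had a nonzero lowest term, of degree $a$ in coordinates centered at $x$, this would fail for some $I$ with $|I|=a$. Hence $\hat{\xi}$ annihilates the bases, and with them the fields $\mathcal{I}_{k}$.\ \ \ $\square$

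\subsection{Projections}

\begin{proposition}\label{proj}
Let $\pi:Z\rightarrow M$ be a dominant map that relates a rational vector field $Y$ to $X$. For very general $z$, every element of the Galois algebra $\mathfrak{g}_{z}$ of $Y$ is projectable, and $\pi_{\ast}\mathfrak{g}_{z}=\mathfrak{g}_{\pi(z)}$.
\end{proposition}

\emph{Proof.} Consider the variety $Z'=R_{k}Z\times_{M}R_{k}M$ with the vector field $(\hat{Y},\hat{X})$. By Lemma \ref{onto} and Proposition \ref{jets}, $\mathcal{D}(Z')$ projects onto both $j^{k}\mathfrak{g}_{z}$ and $j^{k}\mathfrak{g}_{\pi(z)}$. The map $(\psi,\phi)\mapsto j_{0}^{k}(\phi^{-1}\circ\pi\circ\psi)$ is a first integral on $Z'$. Its differential kills a pair of jets $(\eta,\xi)$ exactly when $\pi_{\ast}\eta=\xi\circ\pi$ to order $k$. So $\pi_{\ast}$ is a well-defined surjection $j^{k}\mathfrak{g}_{z}\rightarrow j^{k}\mathfrak{g}_{\pi(z)}$. These spaces are finite-dimensional, so surjectivity passes to the inverse limit.\ \ \ $\square$

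\section{The Galois algebra of the $n$-body problem}\label{S4}

Fix $n\geq3$, $d\in\{2,3\}$, masses $m_{i}>0$ and nonzero real constants $\kappa_{ij}=\kappa_{ji}$. Gravitation corresponds to $\kappa_{ij}=-m_{i}m_{j}$, but point charges are covered too. Positions $q_{i}$ and velocities $v_{i}$ lie in $\C^{d}$, with the standard bilinear form $\langle\cdot,\cdot\rangle$. We write $q_{ij}=q_{i}-q_{j}$ and $v_{ij}=v_{i}-v_{j}$, and we denote unordered pairs of bodies by $\alpha,\beta$. As in \cite{mpc}, the phase space is
\[
M=\left\{(q,v,r):\ \sum m_{i}q_{i}=\sum m_{i}v_{i}=0,\ \ r_{\alpha}^{2}=\langle q_{\alpha},q_{\alpha}\rangle\neq0\right\}.
\]
It is smooth of dimension $2d(n-1)$. It is irreducible because the polynomials $\langle q_{\alpha},q_{\alpha}\rangle$ are squarefree and pairwise coprime. Put
\[
\omega=\sum m_{i}\,dq_{i}\wedge dv_{i},\quad T=\frac{1}{2}\sum m_{i}\langle v_{i},v_{i}\rangle,\quad U=\sum\frac{\kappa_{\alpha}}{r_{\alpha}},\quad L=\sum m_{i}\,q_{i}\wedge v_{i}.
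\]
Our conventions are $i_{X_{f}}\omega=df$ and $\{f,g\}=X_{g}f$. Let $H_{\varepsilon}=T+\varepsilon U$ and $H=H_{1}$. From now on, $\mathfrak{g}_{x}$ is the Galois algebra of $X_{H}$.

\subsection{The classical invariants}\label{classical}

The scaling field $S=\sum(2q_{i}\,\partial/\partial q_{i}-v_{i}\,\partial/\partial v_{i})$ satisfies
\[
SH_{\varepsilon}=-2H_{\varepsilon},\qquad SL=L,\qquad\mathcal{L}_{S}\,\omega=\omega.
\]
Let $\varepsilon\in\{0,1\}$ and let $x$ be a general point. The distribution
\[
\mathcal{K}^{\varepsilon}=\Ker dH_{\varepsilon}\cap\Ker dL
\]
has rank $\rho+2$, with $\rho$ as in (\ref{rho}). The kernel of $\omega$ on $\mathcal{K}^{\varepsilon}$ is spanned by $X_{H_{\varepsilon}}$ and the infinitesimal rotation $X_{\mathrm{rot}}$ that fixes the angular momentum. So $\omega$ has rank $\rho$ on $\mathcal{K}^{\varepsilon}$.

The fields $X_{H_{\varepsilon}}$, $S$ and the infinitesimal rotations are independent near $x$, and they span an involutive distribution of corank $\rho+1$. Let $\mathcal{O}^{\varepsilon}$ be the ring of formal series at $x$ annihilated by all of them. It is a ring of power series in $\rho+1$ variables. Choose a branch $h=H_{\varepsilon}^{-1/2}$, so that $Sh=h$, and define
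\[
\mathfrak{p}^{\varepsilon}=\{X_{hg}:g\in\mathcal{O}^{\varepsilon}\},\qquad\mathfrak{s}^{\varepsilon}=\mathfrak{p}^{\varepsilon}\oplus\C X_{H_{\varepsilon}}.
\]
The formula $[g,g']=h\{g,g'\}$ defines a Poisson bracket on $\mathcal{O}^{\varepsilon}$, and $\{hg,hg'\}=h[g,g']$. Hence $\mathfrak{s}^{\varepsilon}$ is a closed Lie algebra in which $X_{H_{\varepsilon}}$ is central. We omit the superscript when $\varepsilon=1$.

Since $SH_{\varepsilon}\neq0$, the differential $dH_{\varepsilon}$ is independent of the $dg$ with $g\in\mathcal{O}^{\varepsilon}$. Together they span the annihilator of $X_{H_{\varepsilon}}$ and the rotations. It follows that $\mathcal{K}_{x}^{\varepsilon}$ is spanned by $X_{H_{\varepsilon}}(x)$ and the vectors $X_{g}(x)$. Therefore
\begin{equation}
\{\xi(x):\xi\in\mathfrak{p}^{\varepsilon}\}=\mathcal{K}_{x}^{\varepsilon},\label{values}
\end{equation}
and the bracket $[\cdot,\cdot]$ has constant rank $\rho$.

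For $k\geq1$, the $k$-jet of $X_{hg+cH_{\varepsilon}}$ determines $c$ and the $(k+1)$-jet of $g$, because $1$, $h$ and $H_{\varepsilon}$ have independent $2$-jets. Thus
\begin{equation}
\dim j^{k}\mathfrak{s}^{0}=\dim j^{k}\mathfrak{s}=1+\binom{k+\rho+2}{\rho+1},\qquad k\geq1.\label{dims}
\end{equation}

\begin{proposition}\label{upper}
For general $x$ we have $\mathfrak{g}_{x}\subset\mathfrak{s}$.
\end{proposition}

\emph{Proof.} An element of $\mathfrak{g}_{x}$ preserves $\omega$, $H$ and $L$, so it is $X_{f}$ with $\{f,H\}=\{f,L\}=0$. The form $\zeta=i_{S}\omega$ satisfies
\begin{equation}
d\zeta=\omega,\qquad\mathcal{L}_{X_{f}}\zeta=d(f-Sf),\qquad\mathcal{L}_{X_{H}}\zeta=3\,dH.\label{zeta}
\end{equation}
Let $\tau\in\C(R_{1}M)$ be the quotient of the values of $\zeta$ and $dH$ on the first vector of the frame. Then $\hat{X}_{H}\tau=3$, so the $\Delta_{a}\tau$ are differential invariants. Hence all the total derivatives of $\hat{X}_{f}\tau$ vanish, and $\hat{X}_{f}\tau$ is a constant $3c$. By (\ref{zeta}), $f-Sf=3cH+c'$ with $c'$ constant. So $f_{0}=f-cH-c'$ satisfies $Sf_{0}=f_{0}$, and $f_{0}/h\in\mathcal{O}$.\ \ \ $\square$

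\subsection{The limit of free motion}

Fix $k$ and put $K=\C(R_{k}M)$. Let $\mathcal{J}\subset K(\varepsilon)$ be the field of first integrals of $\hat{X}_{H_{\varepsilon}}$, where $\varepsilon$ is now an indeterminate. The values at $\varepsilon=0$ of the elements of $\mathcal{J}$ that have no pole there form a subfield $\mathcal{I}_{k}^{0}\subset K$. The next statement is a form of Ziglin's lemma.

\begin{lemma}\label{ziglin}
$\trdeg(K/\mathcal{I}_{k})\geq\trdeg(K/\mathcal{I}_{k}^{0})$.
\end{lemma}

\emph{Proof.} The map $(q,v,r)\mapsto(q/\varepsilon,v,r/\varepsilon)$ pulls $X_{H}$ back to $\varepsilon X_{H_{\varepsilon}}$. It induces an automorphism of $K(\varepsilon)$ that sends $\mathcal{I}_{k}(\varepsilon)$ into $\mathcal{J}$. So $\trdeg(K/\mathcal{I}_{k})\geq\trdeg(K(\varepsilon)/\mathcal{J})$. Suppose now that some elements of $K$ satisfy a polynomial relation over $\mathcal{J}$. Divide it by a coefficient of lowest order in $\varepsilon$ and set $\varepsilon=0$. The result is a nontrivial relation over $\mathcal{I}_{k}^{0}$. So $\trdeg(K(\varepsilon)/\mathcal{J})\geq\trdeg(K/\mathcal{I}_{k}^{0})$.\ \ \ $\square$

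\bigskip

Let $B\subset M$ be a small ball around a general point. Choose on $B$ branches of
\[
|v_{\alpha}|=\langle v_{\alpha},v_{\alpha}\rangle^{1/2},\qquad\ell_{\alpha}=\left(r_{\alpha}^{2}|v_{\alpha}|^{2}-\langle q_{\alpha},v_{\alpha}\rangle^{2}\right)^{1/2},
\]
and of the functions
\[
D_{\alpha}=\frac{\kappa_{\alpha}}{|v_{\alpha}|},\qquad E_{\alpha}=D_{\alpha}\log\frac{|v_{\alpha}|^{2}}{\ell_{\alpha}}.
\]
Put $\partial_{\alpha}=X_{D_{\alpha}}$. These fields translate the positions by amounts that depend only on the velocities. So they commute and they annihilate the functions of $v$. Moreover, $\partial_{\alpha}$ moves $q_{\alpha}$ in the direction of $v_{\alpha}$, so that $\partial_{\alpha}E_{\alpha}=0$.

Let $\mathfrak{l}$ be the set of holomorphic functions $f$ on $B$ such that $\hat{X}_{f}$ annihilates $\mathcal{I}_{k}^{0}$ for all $k$. It is a Lie algebra under the Poisson bracket.

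\begin{proposition}\label{residue}
The algebra $\mathfrak{l}$ contains $T$, every $D_{\alpha}$, and the functions $\partial_{\beta}^{a}E_{\alpha}$ for $\alpha\neq\beta$ and $a\geq2$.
\end{proposition}

\emph{Proof.} Let $F_{0}+\varepsilon F_{1}+\varepsilon^{2}F_{2}+\cdots$ be the expansion of an element of $\mathcal{J}$, with $F_{j}\in K$. Then
\[
\hat{X}_{T}F_{0}=0,\qquad\hat{X}_{T}F_{j+1}=-\hat{X}_{U}F_{j}.
\]
The first equation gives $T\in\mathfrak{l}$. For a function $f$ on $M$ or on $R_{k}M$, let $f(t)$ be its composition with the free flow $(q,v)\mapsto(q+tv,v)$ or with its prolongation. That flow is symplectic, so
\begin{equation}
\frac{dF_{1}(t)}{dt}=-\hat{X}_{U(t)}F_{0},\qquad\frac{dF_{2}(t)}{dt}=-\hat{X}_{U(t)}F_{1}(t).\label{dyson}
\end{equation}
Each $F_{j}(t)$ is a polynomial in the square roots $r_{\alpha}(t)$, with coefficients rational in $t$ and in the frame.

The zeros of the quadratic polynomials $r_{\alpha}(t)^{2}$ are simple and pairwise distinct, and a loop around one of them changes the sign of just one $r_{\alpha}(t)$. So, for \emph{every} system of signs $\mu=(\mu_{\alpha})$, there is a path from $t=0$ to a neighborhood of infinity along which $r_{\alpha}(t)$ becomes asymptotic to $\mu_{\alpha}|v_{\alpha}|t$. Since $B$ is small, the same path serves for all its points. We continue (\ref{dyson}) along it. The $F_{j}(t)$ become Laurent series in $1/t$, with coefficients meromorphic on $R_{k}B$, and
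\[
U(t)=t^{-1}\sum\mu_{\alpha}D_{\alpha}+O(t^{-2}).
\]
The derivative of a Laurent series has no term in $t^{-1}$. So the first equation of (\ref{dyson}) gives $\sum\mu_{\alpha}\hat{X}_{D_{\alpha}}F_{0}=0$ for all $\mu$, and hence
\begin{equation}
\hat{X}_{D_{\alpha}}F_{0}=0\quad\text{for all }\alpha.\label{first}
\end{equation}

To use the second equation we need the constant term of $F_{1}(t)$. The function
\[
\chi=\sum D_{\alpha}\log\frac{|v_{\alpha}|r_{\alpha}+\langle q_{\alpha},v_{\alpha}\rangle}{\ell_{\alpha}}
\]
satisfies $d\chi(t)/dt=U(t)$. So, near $t=0$,
\[
F_{1}(t)=G-\hat{X}_{\chi(t)}F_{0},
\]
where $G$ is meromorphic on $R_{k}B$ and does not depend on $t$. This identity persists along each path, with the same $G$ for all $\mu$. The product of the two expressions $|v_{\alpha}|r_{\alpha}\pm\langle q_{\alpha},v_{\alpha}\rangle$ is $\ell_{\alpha}^{2}$, which does not depend on $t$. Hence, at the end of the path,
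\[
\chi(t)=\sum\mu_{\alpha}E_{\alpha}+\sum(\mu_{\alpha}\log t+c_{\alpha})D_{\alpha}+O(t^{-1}),
\]
where the $c_{\alpha}$ are constants and the remainder is holomorphic in $1/t$ and in the point of $B$. By (\ref{first}), the second sum contributes nothing to $F_{1}(t)$, so
\[
F_{1}(t)=G-\sum\mu_{\alpha}\hat{X}_{E_{\alpha}}F_{0}+O(t^{-1}).
\]
The term in $t^{-1}$ of the second equation of (\ref{dyson}) now reads
\[
\sum_{\beta}\mu_{\beta}\hat{X}_{D_{\beta}}G=\sum_{\alpha,\beta}\mu_{\alpha}\mu_{\beta}\,\hat{X}_{D_{\beta}}\hat{X}_{E_{\alpha}}F_{0}\qquad\text{for all }\mu.
\]
The characters of the group of signs are linearly independent, so the coefficient of $\mu_{\alpha}\mu_{\beta}$ vanishes for $\alpha\neq\beta$. By (\ref{first}), that coefficient is
\[
\left([\hat{X}_{D_{\beta}},\hat{X}_{E_{\alpha}}]+[\hat{X}_{D_{\alpha}},\hat{X}_{E_{\beta}}]\right)F_{0}.
\]
Therefore $\partial_{\beta}E_{\alpha}+\partial_{\alpha}E_{\beta}\in\mathfrak{l}$. Since $D_{\beta}\in\mathfrak{l}$, we may apply $\partial_{\beta}$ any number of times. This removes the second term, because $\partial_{\beta}\partial_{\alpha}E_{\beta}=\partial_{\alpha}\partial_{\beta}E_{\beta}=0$.\ \ \ $\square$

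\subsection{Generation of all the jets}

For each pair $\alpha=\{i,j\}$, choose nonzero vectors $e_{\alpha}^{+}$ and $e_{\alpha}^{-}$, orthogonal to $v_{\alpha}$ and depending holomorphically on it. For $d=3$ they span the two isotropic lines of $v_{\alpha}^{\perp}$, and for $d=2$ they are equal. Put $b_{ij}^{\pm}=\langle q_{ij},e_{\alpha}^{\pm}\rangle$. Then $\ell_{\alpha}^{2}$ is the product of $b_{ij}^{+}b_{ij}^{-}$ and a function of $v$. For distinct $i,j,l$, define
\[
u_{ij,l}^{\pm}=\frac{\langle v_{il},e_{\alpha}^{\pm}\rangle}{|v_{il}|^{3}\,b_{ij}^{\pm}}.
\]
These functions do not depend on the scale of $e_{\alpha}^{\pm}$. They are invariant under the free flow, the rotations and $S$, so they define elements of $\mathcal{O}^{0}$.

For $\beta=\{i,l\}$ we have $\partial_{\beta}b_{ij}^{\pm}=-(\kappa_{il}/m_{i})\,u_{ij,l}^{\pm}b_{ij}^{\pm}$, which is a function of $v$ alone. Consequently,
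\begin{equation}
\partial_{\beta}^{a}E_{\alpha}=\frac{(a-1)!}{2}\left(\frac{\kappa_{il}}{m_{i}}\right)^{a}D_{\alpha}\left[(u_{ij,l}^{+})^{a}+(u_{ij,l}^{-})^{a}\right].\label{powers}
\end{equation}

Fix a general $x\in B$. Let $V$ be the space of the differentials at $x$ of the elements of $\mathcal{O}^{0}$, with the skew form induced by $[\cdot,\cdot]$.

\begin{lemma}\label{span}
The differentials $du_{ij,l}^{\pm}$ span $V$.
\end{lemma}

\emph{Proof.} Since $\langle v_{il},e_{\alpha}^{\pm}\rangle=\langle v_{jl},e_{\alpha}^{\pm}\rangle$, we have
\begin{equation}
u_{ji,l}^{\pm}/u_{ij,l}^{\pm}=-|v_{il}|^{3}/|v_{jl}|^{3}.\label{ratio}
\end{equation}
Let $(\delta q,\delta v)$ be a vector killed by all the $du_{ij,l}^{\pm}$. We must show that it is a combination of $S$, a rotation and $X_{T}$. By (\ref{ratio}) it preserves all the ratios of the $|v_{\alpha}|$. After subtracting a multiple of $S$, it preserves every $|v_{\alpha}|$. An infinitesimal motion of points in general position that preserves their mutual distances and their center of mass is a rotation. So, after subtracting a rotation, $\delta v=0$.

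Now $\delta b_{ij}^{\pm}=0$, which means that $\delta q_{ij}=c_{ij}v_{ij}$ for some numbers $c_{ij}$. For each triple we get $c_{ij}v_{ij}+c_{jl}v_{jl}+c_{li}v_{li}=0$. The vectors $v_{ij}$ and $v_{jl}$ are independent, so the three coefficients are equal. Hence all the $c_{ij}$ are equal, and the vector is a multiple of $X_{T}$.\ \ \ $\square$

\begin{proposition}\label{generate}
For every $k$, the $k$-jets at $x$ of the fields $X_{f}$ with $f\in\mathfrak{l}$ include $j^{k}\mathfrak{s}^{0}$.
\end{proposition}

\emph{Proof.} Consider the $g\in\mathcal{O}^{0}$ such that $hg$ is the Taylor series of an element of $\mathfrak{l}$. Their lowest homogeneous parts span a graded subspace $\mathcal{G}$ of the symmetric algebra of $V$. It is closed under the constant Poisson bracket defined by the skew form of $V$. As $T\in\mathfrak{l}$, it suffices to prove that $\mathcal{G}$ is the whole symmetric algebra. Powers of linear forms span that algebra, so we must show that the Zariski closed cone
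\[
\mathcal{Q}=\{\xi\in V:\ \xi^{a}\in\mathcal{G}\text{ for all }a\geq0\}
\]
is all of $V$.

\smallskip

$(1)$ \emph{Each $du_{ij,l}^{\pm}$ lies in $\mathcal{Q}$.} We drop the lower indices. By Proposition \ref{residue} and (\ref{powers}), $\mathfrak{l}$ contains $D_{\alpha}\,[P(u^{+})+P(u^{-})]$ for every polynomial $P(z)$ divisible by $z^{2}$. Note that $D_{\alpha}/h$ is a unit of $\mathcal{O}^{0}$, and that the numbers $z_{\pm}=u^{\pm}(x)$ are nonzero. If $d=2$, then $u^{+}=u^{-}$, and we take $P=z^{2}(z-z_{+})^{a}$. If $d=3$, then $z_{+}\neq z_{-}$, because $b^{+}$ and $b^{-}$ are independent linear forms in $q$. In this case we take $P=z^{2}(z-z_{+})^{a}(z-z_{-})^{a+1}$. Either way we obtain $(du^{+})^{a}\in\mathcal{G}$. The same argument applies to $u^{-}$.

\smallskip

$(2)$ \emph{If two linear subspaces contained in $\mathcal{Q}$ are not orthogonal, their sum is contained in $\mathcal{Q}$.} Let $\xi,\eta\in\mathcal{Q}$ with $[\xi,\eta]\neq0$. Bracketing $\eta^{a}$ repeatedly with $\xi^{2}$ gives nonzero multiples of all the monomials $\xi^{j}\eta^{a-j}$. So $\xi+\eta\in\mathcal{Q}$. Such pairs are dense in the product of the two subspaces, and $\mathcal{Q}$ is closed.

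\smallskip

$(3)$ \emph{Conclusion.} The Poisson brackets of $b_{ij}^{\pm}$ with $\log|v_{ij}|$, $\log|v_{il}|$ and $\log|v_{jl}|$ are
\[
0,\qquad\frac{\langle v_{il},e_{\alpha}^{\pm}\rangle}{m_{i}|v_{il}|^{2}},\qquad-\frac{\langle v_{il},e_{\alpha}^{\pm}\rangle}{m_{j}|v_{jl}|^{2}}.
\]
They are pairwise distinct at $x$. Every function $u$ attached to the pair $\{i,j\}$ is a function of $v$ divided by $b_{ij}^{\pm}$. So it has a nonzero bracket with the ratio of any two of $|v_{ij}|$, $|v_{il}|$, $|v_{jl}|$, for every $l$.

By (\ref{ratio}) and steps $(1)$ and $(2)$, it follows that $du_{ij,l}^{\pm}$ and $du_{ji,l}^{\pm}$ span a plane $V_{ij,l}^{\pm}\subset\mathcal{Q}$. This plane contains $d(|v_{il}|/|v_{jl}|)$. Hence it is not orthogonal to any of the planes attached to the pairs $\{i,j\}$, $\{i,l\}$ and $\{j,l\}$. So any two of our planes are joined by a chain in which consecutive planes are not orthogonal. By step $(2)$, the sum of all of them lies in $\mathcal{Q}$. By Lemma \ref{span}, that sum is $V$.\ \ \ $\square$

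\bigskip

We can now prove the central result of the paper.

\begin{theorem}\label{main}
For all $n\geq3$, $d\in\{2,3\}$, $m_{i}>0$ and $\kappa_{ij}\neq0$, the Galois algebra of the $n$-body problem at a very general point $x$ is
\[
\mathfrak{g}_{x}=\mathfrak{s}=\left\{X_{f}:\ \{f,H\}=0,\ \ \{f,L\}=0,\ \ f-Sf\in\C H\right\},
\]
where $f$ ranges over the formal power series at $x$.
\end{theorem}

\emph{Proof.} Let $k\geq1$. Proposition \ref{jets}, Lemma \ref{ziglin}, Proposition \ref{generate} and (\ref{dims}) give, in this order,
\[
\dim j^{k}\mathfrak{g}_{x}=\trdeg(K/\mathcal{I}_{k})\geq\trdeg(K/\mathcal{I}_{k}^{0})\geq\dim j^{k}\mathfrak{s}^{0}=\dim j^{k}\mathfrak{s}.
\]
By Proposition \ref{upper}, $j^{k}\mathfrak{g}_{x}=j^{k}\mathfrak{s}$. Both algebras are closed, so they coincide.\ \ \ $\square$

\section{Solutions of the Hamilton-Jacobi equation and irreducibility}\label{S5}

In this section we show that the algebra $\mathfrak{s}$ is too large to be exhausted by a tower of order less than $\rho$. We then apply this fact to partial solutions and trajectories, and we finish with complete solutions and integral invariants.

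\subsection{Towers over the phase space}

By Darboux's theorem, $\mathcal{O}=\C[[y_{0},y_{1},\dots,y_{\rho}]]$, where $y_{0}$ is a Casimir and $y_{1},\dots,y_{\rho}$ are canonical coordinates. Let $\mathfrak{h}$ be the Lie algebra of formal Hamiltonian vector fields on $\C^{\rho}$, and let $\mathfrak{h}_{k}$ be the subspace of those with zero $k$-jet. Note that $\dim\mathfrak{h}/\mathfrak{h}_{k}$ grows like $k^{\rho}$. Sending $X_{hg+cH}$ to the Hamiltonian field of $g|_{y_{0}=0}$ defines a continuous surjective homomorphism $\varpi:\mathfrak{s}\rightarrow\mathfrak{h}$.

\begin{lemma}\label{ideal}
An ideal of $\mathfrak{s}$ that is not contained in $\Ker\varpi$ contains $\mathfrak{p}$. In particular, $\mathfrak{h}$ is simple.
\end{lemma}

\emph{Proof.} Up to sign, the brackets with $y_{1},\dots,y_{\rho}$ are the partial derivatives in these variables. So the ideal has an element $X_{hg+cH}$ in which $g$ has a nonzero linear term in $y_{1},\dots,y_{\rho}$. Then $[g,\cdot]$ is a formal vector field that does not vanish at the origin. Such a field can be rectified, so it maps $\mathcal{O}$ onto $\mathcal{O}$.\ \ \ $\square$

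\begin{lemma}\label{growth}
Let $\mathfrak{a}$ be a closed Lie algebra of formal vector fields, and let $\psi:\mathfrak{a}\rightarrow\mathfrak{h}$ be a continuous surjective homomorphism. Let $\mathfrak{v}_{0}\supset\mathfrak{v}_{1}\supset\cdots$ be closed subspaces of $\mathfrak{a}$ with $[\mathfrak{a},\mathfrak{v}_{k+1}]\subset\mathfrak{v}_{k}$ and $\psi(\bigcap\mathfrak{v}_{k})=0$. Then there is $k_{0}$ such that $\psi(\mathfrak{v}_{k_{0}+k})\subset\mathfrak{h}_{k}$ for all $k\geq0$.
\end{lemma}

\emph{Proof.} In the continuous dual of $\mathfrak{a}$, the annihilator of $\bigcap\mathfrak{v}_{k}$ is the union of the annihilators of the $\mathfrak{v}_{k}$. So the finitely many components of $\eta\mapsto\psi(\eta)(0)$ vanish on some $\mathfrak{v}_{k_{0}}$. This is the case $k=0$. Assume the claim for $k$, and let $\eta\in\mathfrak{v}_{k_{0}+k+1}$. Then $\psi(\eta)$ and $[\mathfrak{h},\psi(\eta)]$ lie in $\mathfrak{h}_{k}$. Since $\mathfrak{h}$ contains the constant fields, $\psi(\eta)\in\mathfrak{h}_{k+1}$.\ \ \ $\square$

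\begin{proposition}\label{key}
Let $\pi:Z\rightarrow M$ be a dominant map that relates a rational vector field $Y$ to $X_{H}$. Consider rational $1$-forms on $Z$ that vanish on $Y$ and form a tower of order $p<\rho$ at a general point. Let $\mathcal{F}$ be their common kernel. Then $\pi_{\ast}\mathcal{F}_{z}\supset\mathcal{K}_{\pi(z)}$ for very general $z$.
\end{proposition}

\emph{Proof.} Let $\mathcal{E}_{j}$ be the span of the first $j$ blocks, with $\mathcal{E}_{0}=0$. It is an integrable Pfaffian system. By Cartan's formula, $Y$ preserves $\mathcal{E}_{j}$. If the $j$-th block is a matrix $\Theta$, then $Y$ also preserves $\Theta$ modulo $\mathcal{E}_{j-1}$. By Remark \ref{inv}, the Galois algebra $\mathfrak{g}_{z}$ of $Y$ preserves the same objects. So the elements of $\mathfrak{g}_{z}$ annihilated by $\mathcal{E}_{j}$ form a closed ideal $\mathfrak{a}_{j}$.

By Proposition \ref{proj} and Theorem \ref{main}, $\psi=\varpi\circ\pi_{\ast}$ maps $\mathfrak{a}_{0}=\mathfrak{g}_{z}$ onto $\mathfrak{h}$. We claim that $\psi(\mathfrak{a}_{j})=\mathfrak{h}$ for all $j$. Otherwise, since $\mathfrak{h}$ is simple, there is $j$ with $\psi(\mathfrak{a}_{j-1})=\mathfrak{h}$ and $\psi(\mathfrak{a}_{j})=0$. Put $\mathfrak{a}=\mathfrak{a}_{j-1}$. Take holomorphic coordinates $(s,w,w')$ centered at $z$ such that $\mathcal{E}_{j-1}=\langle ds\rangle$ and $\mathcal{E}_{j}=\langle ds,dw\rangle$. The elements of $\mathfrak{a}$ have the form
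\[
\eta=A(s,w)\,\frac{\partial}{\partial w}+A'(s,w,w')\,\frac{\partial}{\partial w'}.
\]

Let $\mathfrak{n}$ be the ideal of $\mathfrak{a}$ defined by $A(0,w)=0$. Apply Lemma \ref{growth} to the subspaces $\mathfrak{v}_{k}$ defined by $A\in(s,w)^{k}$, whose intersection is $\mathfrak{a}_{j}$. An iterated bracket of $k$ elements of $\mathfrak{n}$ has $A\in(s)^{k}$, so $\psi$ sends it into $\mathfrak{h}_{0}$ when $k$ is large. As $[\mathfrak{h},\mathfrak{h}]=\mathfrak{h}$, this excludes $\psi(\mathfrak{n})=\mathfrak{h}$. Hence $\psi(\mathfrak{n})=0$.

We may now apply Lemma \ref{growth} to the subspaces $\mathfrak{v}_{k}'$ defined by $A(0,w)\in(w)^{k}$, whose intersection is $\mathfrak{n}$. For some $k_{0}$ we obtain
\begin{equation}
\dim\mathfrak{h}/\mathfrak{h}_{k}\leq\dim\mathfrak{a}/\mathfrak{v}_{k_{0}+k}'\qquad\text{for all }k.\label{compare}
\end{equation}
If the $j$-th block is of the first kind, then $w$ has at most $p$ components, and the right side of (\ref{compare}) is $O(k^{p})$. Suppose that the block is a matrix $\Theta$. On the leaf $s=0$ we have $d\Theta=-\Theta\wedge\Theta$ and $\mathcal{L}_{\eta}\Theta=0$. So the matrix $c=\Theta(\eta)$ satisfies $dc=c\,\Theta-\Theta\,c$ there, and it is determined by its value at $z$. In turn, $c$ determines $A(0,w)$. Thus $\mathfrak{a}/\mathfrak{n}$ is finite-dimensional, and the right side of (\ref{compare}) is bounded. Both cases are impossible, because the left side grows like $k^{\rho}$. This proves the claim.

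For the last $j$, the ideal $\pi_{\ast}\mathfrak{a}_{j}$ of $\mathfrak{s}$ contains $\mathfrak{p}$, by Lemma \ref{ideal}. It remains to evaluate at $z$ and use (\ref{values}).\ \ \ $\square$

\subsection{Partial solutions and trajectories}

Let $\Bbbk\subset\C$ be the algebraic closure of $\mathbb{Q}(m_{i},\kappa_{ij})$.

\begin{definition}
A point of $M$ is \textbf{generic} if it lies on no proper subvariety defined over $\Bbbk$.
\end{definition}

Since $\Bbbk$ is countable, Lebesgue almost every real initial condition is generic.

Whatever the fibration $\Pi$ may be, a local holomorphic solution of the $\Pi$-HJE for $(M,X_{H})$ is an immersion $\sigma:N\rightarrow M$ such that
\begin{equation}
X_{H}\circ\sigma=\sigma_{\ast}\circ X^{\sigma}\label{hje}
\end{equation}
for a vector field $X^{\sigma}$ on $N$ \cite[Sec.~2.1]{gp}. We take $N$ to be a connected open subset of a coordinate space.

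\begin{theorem}\label{partial}
Let $\sigma:N\rightarrow M$ be a holomorphic immersion that satisfies $(\ref{hje})$ and whose image contains a generic point. Suppose that the germ of $\sigma$ at some point belongs to $\mathcal{C}_{\rho-1}$. Then
\[
\Ker dH\cap\Ker dL\subset\operatorname{Im}\sigma_{\ast}
\]
wherever $dH$ and $dL$ are independent. That is, $\operatorname{Im}\sigma$ is locally a union of level sets of the energy and the angular momentum.
\end{theorem}

\emph{Proof.} By Cramer's rule, the components $X_{i}^{\sigma}$ of $X^{\sigma}$ also belong to $\mathcal{C}_{\rho-1}$. Proposition \ref{pres} gives a germ $u(s)$, with a presentation $(\theta_{j})$ of order $\rho-1$, whose components include those of $\sigma$ and of $X^{\sigma}$.

Let $Z$ be the zero set of the polynomials over $\Bbbk$ that vanish on the graph of $u$. They form a prime ideal and $\Bbbk$ is algebraically closed, so $Z$ is irreducible. The coordinates corresponding to $\sigma$ define a map $\pi:Z\rightarrow M$ over $\Bbbk$. A polynomial over $\Bbbk$ that vanishes on $\pi(Z)$ vanishes on $\sigma(N)$, by analytic continuation, and hence at a generic point. So $\pi$ is dominant.

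Let $\nabla_{i}$ be the rational vector fields that are killed by the $\theta_{j}$ and project to $\partial/\partial s_{i}$. They are defined over $\mathbb{Q}$ and tangent to the graph, so they are tangent to $Z$. Put $Y=\sum X_{i}^{\sigma}\nabla_{i}$, where the $X_{i}^{\sigma}$ are read as coordinates. Where the coframe is regular, the identity $\pi_{\ast}Y=X_{H}\circ\pi$ and the tower conditions are algebraic equations over $\Bbbk$. They hold on the graph, so they hold on $Z$.

Restrict the $\theta_{j}$ to $Z$ and apply Proposition \ref{key}, in which $\mathcal{F}$ is now the span of the $\nabla_{i}$. We find that the kernel of $d\left((H,L)\circ\pi\right)$ on $\mathcal{F}$ has dimension at least $\rho+2$ at very general points. This is a closed condition, so it holds on the graph. Thus
\[
\dim\Ker d\left((H,L)\circ\sigma\right)\geq\rho+2
\]
on an open subset of $N$, and then on all of $N$. Since $\sigma$ is an immersion and $\mathcal{K}$ has rank $\rho+2$, the theorem follows.\ \ \ $\square$

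\bigskip

As $\mathcal{K}$ is not isotropic, we obtain the following.

\begin{corollary}
No isotropic solution of a $\Pi$-HJE for $(M,X_{H})$ that meets a generic point belongs to $\mathcal{C}_{\rho-1}$. In particular, if $W$ solves $(\ref{chje})$ and the graph of $dW$ meets a generic point, then $W\notin\mathcal{C}_{\rho-1}$.
\end{corollary}

For trajectories, the obstruction applies to each coordinate separately, and the bound $\rho$ is sharp.

\begin{theorem}\label{traj}
Let $\Gamma(t)$ be the germ at $t=0$ of a trajectory of the $n$-body problem with $\Gamma(0)$ generic.
\begin{enumerate}
\item $\Gamma$ belongs to $\mathcal{C}_{\rho}$.
\item If $f\in\Bbbk(M)$ is not a first integral, then $f\circ\Gamma$ does not belong to $\mathcal{C}_{\rho-1}$. This applies to every Cartesian coordinate and to every mutual distance.
\end{enumerate}
\end{theorem}

\emph{Proof.} $(1)$ This is the classical reduction. On the level set of $(H,L)$ through $\Gamma(0)$, the fields $X_{H}$ and $X_{\mathrm{rot}}$ are independent and commute. Parametrize algebraically a hypersurface of this level set transverse to $X_{\mathrm{rot}}$, and rotate it by an angle $\varphi$. This gives coordinates $(\varphi,\tau,w)$ of class $\mathcal{C}_{1}$, with $w\in\C^{\rho}$, in which $X_{H}$ does not depend on $\varphi$. We may assume that $X_{H}\tau\neq0$. Then $w(\tau)$ solves a system of order $\rho$, the functions $\varphi(\tau)$ and $t(\tau)$ are quadratures, and one inversion gives $\Gamma$.

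\smallskip

$(2)$ Let $\mathcal{F}\subset\mathcal{K}$ be the common kernel of $dH$, $dL$ and all the $d(X_{H}^{a}f)$ with $a\geq0$. It is a rational, integrable and $X_{H}$-invariant distribution, and it does not contain $X_{H}$. We claim that its rank is at most $2$.

Suppose not, and let $x$ be very general. The common kernel in $\mathcal{K}_{x}$ of the $dg$ with $g\in\mathcal{O}$ is spanned by $X_{H}$ and $X_{\mathrm{rot}}$. So some $\xi\in\mathcal{F}_{x}$ is not killed by all of them. If $g(x)=0$, the field $X_{hg^{2}}\in\mathfrak{g}_{x}$ vanishes at $x$, and its linear part sends $\xi$ to $2h(x)\,dg(\xi)\,X_{g}(x)$. By Remark \ref{inv}, this vector lies in $\mathcal{F}_{x}$. So $X_{g}(x)\in\mathcal{F}_{x}$ whenever $dg(\xi)\neq0$, and by linearity for all $g$. These vectors form the hyperplane $\mathcal{K}_{x}\cap\Ker\zeta$ of $\mathcal{K}_{x}$, on which $\omega$ has rank $\rho$. Hence $\mathcal{F}=\mathcal{K}\cap\Ker\zeta$. But then the integrability of $\mathcal{F}$ forces $\omega=d\zeta$ to vanish on it. This contradiction proves the claim.

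Since $\Gamma(0)$ is generic, there are local coordinates $(s,w)$ at that point such that the $s_{i}$ are chosen among $H$, the components of $L$ and the $X_{H}^{a}f$, while $w$ consists of at most two components of $(q,v)$. If $f\circ\Gamma\in\mathcal{C}_{\rho-1}$, then $s\circ\Gamma\in\mathcal{C}_{\rho-1}$, and $w\circ\Gamma$ solves a system of order at most $2<\rho$ with coefficients in that class. So $\Gamma\in\mathcal{C}_{\rho-1}$. This contradicts Theorem \ref{partial} for $\sigma=\Gamma$.\ \ \ $\square$

\begin{example}
For three bodies in space, $\rho=6$. Whatever the masses, and for almost every initial condition, the distance $r_{12}(t)$ is given by no finite formula made of algebraic functions, quadratures, compositions, inversions, solutions of linear equations and solutions of nonlinear equations of order at most five.
\end{example}

\subsection{Complete solutions}

For complete solutions we can allow many more functions. Let $\mathcal{S}$ be the smallest class of germs that contains the polynomials and \emph{all} the holomorphic germs in at most $\rho$ variables, and that is closed under O1--O4 with no bound on the order in O4.

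For a germ $F$, let $\delta_{F}(k)$ be the transcendence degree over $\C$ of the field generated by the independent variables and the derivatives of $F$ of order at most $k$. The following count goes back to Hilbert and Ostrowski \cite{ost}.

\begin{lemma}\label{count}
If $F\in\mathcal{S}$, then $\delta_{F}(k)=O(k^{\rho})$.
\end{lemma}

\emph{Proof.} The bound is clear for polynomials and for germs in at most $\rho$ variables. Consider a function produced by one of O1--O4. Its derivatives of order at most $k$ are rational expressions in a fixed finite set of functions and in the derivatives of order at most $k+1$ of the data, the latter composed with fixed maps. Composition with a map induces a ring homomorphism, so it does not increase the transcendence degree. The bound is therefore preserved.\ \ \ $\square$

\begin{theorem}\label{complete}
Let $F$ be a holomorphic first integral of the $n$-body problem on a ball of $M$, and suppose that $dF$ does not vanish identically on $\Ker dH\cap\Ker dL$. Then
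\[
\delta_{F}(k)\geq\binom{k+\rho+1}{\rho+1}\qquad\text{for all }k,
\]
and so no germ of $F$ belongs to $\mathcal{S}$. Consequently, if a local complete solution $\Sigma:N\times\Lambda\rightarrow M$ of a $\Pi$-HJE belongs to $\mathcal{S}$, its parameters $\lambda$ are, near a general point, functions of $H$ and $L$ alone.
\end{theorem}

\emph{Proof.} Let $Z\subset J^{k}(M,\C)$ be the Zariski closure of the graph of $j^{k}F$. Its general fiber $Z_{x}$ has dimension $\delta_{F}(k)-\dim M$. The fiberwise polynomials of a given bounded degree that vanish on the graph form a rational subbundle of a bundle associated with $R_{k}M$. This subbundle is $X_{H}$-invariant, because $F$ is. If the degree is large, it defines $Z_{x}$ for general $x$.

Take a very general $x$ in the ball at which $dF$ does not vanish on $\mathcal{K}_{x}$. The elements of $\mathfrak{g}_{x}$ that vanish at $x$ act linearly on $J_{x}^{k}(M,\C)$. By Remark \ref{inv}, the connected group they generate preserves $Z_{x}$. Looking at the orbit of $j_{x}^{k}F$ and using Theorem \ref{main}, we get
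\begin{equation}
\delta_{F}(k)-\dim M\geq\dim\left\{j_{x}^{k}(\xi F):\ \xi\in\mathfrak{p},\ \xi(x)=0\right\}.\label{orbit}
\end{equation}
Since $\{F,H\}=0$, we have
\[
X_{hg}F=\sum_{i=0}^{\rho}h\,\{F,y_{i}\}\,\frac{\partial g}{\partial y_{i}},
\]
and some coefficient is nonzero at $x$. Restrict this expression to a submanifold through $x$ on which $y_{0},\dots,y_{\rho}$ are coordinates. It becomes a nonvanishing vector field applied to $g$, so every formal series in $\rho+1$ variables is obtained. The condition $\xi(x)=0$ has codimension $\rho+2\leq\dim M$ in $\mathfrak{p}$. Thus (\ref{orbit}) gives the stated bound, and Lemma \ref{count} shows that $F\notin\mathcal{S}$.

Finally, the $\Lambda$-components of $\Sigma^{-1}$ are first integrals \cite[Sec.~4.1]{gp}, and by O2 they belong to $\mathcal{S}$ if $\Sigma$ does.\ \ \ $\square$

\subsection{Integral invariants}

By (\ref{zeta}), the form $\zeta\wedge dH$ is invariant under $X_{H}$. It is the last of the classical invariants, in the following sense.

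\begin{corollary}\label{forms}
Every $X_{H}$-invariant differential form with algebraic coefficients is an exterior polynomial in $dH$, $dL$, $\omega$ and $\zeta\wedge dH$, with coefficients that are functions of $H$ and $L$.
\end{corollary}

\emph{Proof.} The form is rational on a generically finite cover of $M$. By Proposition \ref{proj}, Remark \ref{inv} and Theorem \ref{main}, its value at a very general $x$ is annihilated by the linear parts of the elements of $\mathfrak{s}$ that vanish at $x$. These include the linear fields with Hamiltonians $dy_{i}\,dy_{j}$ and $(dH)^{2}$. The latter comes from a combination of $h$ and $H$.

Write $T_{x}^{\ast}M$ as a symplectic orthogonal sum
\[
\langle dy_{1},\dots,dy_{\rho}\rangle\oplus\langle dy_{0},\eta\rangle\oplus\langle dH,\zeta\rangle\oplus O.
\]
Both $dy_{0}$ and $O$ annihilate $\mathcal{K}_{x}$, so they lie in $\langle dH,dL\rangle$. Let $\omega_{0}$ and $dy_{0}\wedge\eta$ be the parts of $\omega$ in the first two summands. The Hamiltonian $(dH)^{2}$ acts only on the third summand, and its invariants there are spanned by $1$, $dH$ and $\zeta\wedge dH$.

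The Hamiltonians $dy_{i}\,dy_{j}$ act only on the first two summands. Invariance under $(dy_{0})^{2}$ and under $\mathfrak{sp}(\rho)$ leaves the span of the forms $\omega_{0}^{a}$, $\omega_{0}^{a}\wedge dy_{0}$ and $\omega_{0}^{a}\wedge dy_{0}\wedge\eta$. Modulo polynomials in the invariant forms $dy_{0}$ and $\omega_{0}+dy_{0}\wedge\eta$, only the forms $\omega_{0}^{a}\wedge dy_{0}\wedge\eta$ with $2a<\rho$ remain. They have distinct degrees, and $dy_{0}\,dy_{1}$ sends them to nonzero multiples of $\omega_{0}^{a}\wedge dy_{0}\wedge dy_{1}\neq0$. So they cannot occur.

Hence the value of our form lies in the algebra generated by $dH$, $dL$, $\omega$ and $\zeta\wedge dH$. Its coefficients in a maximal independent set of monomials are algebraic first integrals, and Theorem \ref{complete} applies to them.\ \ \ $\square$

\section{Final comments and future work}

We have determined the Galois algebra of the $n$-body problem. From it we have found which generic solutions of the $\Pi$-HJE can be written down, and the exact order to which the problem can be reduced. The results have two limitations, and each suggests a further problem.

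\textbf{Special levels and special solutions.} Theorems \ref{partial} and \ref{traj} concern generic points, so they do not contain the results of \cite{mpc} on prescribed levels of $H$ and $L$. Some restriction is necessary, because the homographic solutions belong to $\mathcal{C}_{1}$. Our argument confines all the reducible trajectories to countably many proper subvarieties. It would be interesting to list those subvarieties.

\textbf{Definite integrals with parameters.} In $\mathcal{C}_{p}$ a quadrature is a primitive of a closed form, and parameters enter as constants. This covers the integration procedures of Liouville and of \cite{gp}. Through O3 it also covers the periods that satisfy Picard-Fuchs equations. It does not cover an arbitrary definite integral regarded as a function of a parameter, and we do not know whether Theorem \ref{traj} survives that operation. For complete solutions, Theorem \ref{complete} allows such integrals whenever they depend on at most $\rho$ variables.

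\end{document}
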